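\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{{\sc Theorem}}[section]
\newtheorem{lemma}[theorem]{{\sc Lemma}}
\newtheorem{corollary}[theorem]{{\sc Corollary}}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\Sb}{\overline S}
\newcommand{\Mh}{\widehat M}
\newcommand{\Up}{\Upsilon}
\newcommand{\eps}{\varepsilon}
\newcommand{\Br}{\mathbf r}
\newcommand{\Bg}{\mathbf g}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}

\begin{document}
\title{Closed asymptotic curves and the rigidity of thin shells}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the optimal constant $K(h)$ in Korn's first inequality for clamped or closed shells of thickness $h$. The scaling $K(h)\simeq h^{4/3}$ is known for special classes of negatively curved and mixed-type mid-surfaces. We prove $K(h)\ge ch^{4/3}$ for every smooth mid-surface, of any topology and any sign of curvature, that is infinitesimally rigid and has no trapped rays. For negative curvature the absence of trapped rays follows if every closed asymptotic curve is a hyperbolic limit cycle. Apart from one borderline position of the boundary, this hyperbolicity and infinitesimal rigidity are also necessary: if either fails, then $K(h)\le Ch^{3/2}$. The exponent is $4/3$ for all negatively curved discs and for closed tori of revolution with strictly convex profile. On the other hand, there are arbitrarily close real-analytic negatively curved annuli with exponents $4/3$, $3/2$ and $2$. Thus the sign of the Gaussian curvature does not determine the rigidity of a shell.
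\end{abstract}

\section{Introduction}

The resistance of a thin shell $\Omega_h$ to compression depends on how well its strain controls its rotations. In linear elasticity this is measured by the Korn constant, the largest number $K(h)$ such that
\begin{equation}\label{1.1}
K(h)\|\nabla u\|^2_{L^2(\Omega_h)}\le\|e(u)\|^2_{L^2(\Omega_h)},\qquad e(u)=\tfrac12(\nabla u+\nabla u^T),
\end{equation}
for all admissible displacements $u$. The decay of $K(h)$ with the thickness $h$ enters the buckling theory of Grabovsky and Truskinovsky \cite{GT}, and \eqref{1.1} is the linearization of the rigidity estimate of Friesecke, James and M\"uller \cite{FJM}. Plates have $K(h)\simeq h^2$, and curvature can improve this. Grabovsky and Harutyunyan \cite{GH1,GH2} found the exponent $3/2$ for cylinders and other shells with one vanishing principal curvature. Harutyunyan \cite{H} then proved the following: \textit{for a mid-surface cut along one system of principal coordinates, $K(h)\simeq h^{4/3}$ if the Gaussian curvature is negative, and $K(h)\simeq h$ if it is positive and the shell is short.} The first remark in Section 3 of \cite{H} asserts that the same analysis applies to arbitrary shells of nonzero curvature.

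For positive curvature this was confirmed by Yao \cite{Y1}, for all clamped or closed shells. For negative curvature Yao \cite{Y2} obtained the exponent $4/3$ on ``non-characteristic regions'', which are swept out by piecewise non-asymptotic curves subject to compatibility conditions. Chen and Yao obtained it for certain annuli of mixed type \cite{CY1,CY2}, and in nonlinear form for minimal or ruled patches lying in one asymptotic chart \cite{CY3}. These results leave a basic question open: \textit{which shells obey the $h^{4/3}$ law?}

We show that the answer lies in the dynamics of the asymptotic curves. Theorem~\ref{th1} gives a sufficient condition with no assumption on the topology or on the sign of the curvature. It covers the closed torus, which to our knowledge is the first closed shell shown to have exponent $4/3$. For negative curvature, Theorem~\ref{th2} and Corollary~\ref{cor} turn it into a necessary and sufficient condition and exhibit a gap between the exponents $4/3$ and $3/2$. Theorem~\ref{th4} shows that both ends of the remaining range $[3/2,2]$ are attained. In particular, the assertion of \cite{H} about arbitrary shells is false.

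Let us describe the proof and its sources. The arguments in \cite{H,Y2,CY2} rest on a Korn--Poincar\'e inequality, which bounds the tangential displacement by the strain in $L^2$. We work two derivatives higher, with an $H^1$ estimate for the normal displacement, and apply it after smoothing at the scale $h^{1/3}$. The estimate comes from an escape function and a positive commutator. This method is standard in microlocal analysis; the closest uses are by Colin de Verdi\`ere and Saint-Raymond \cite{CS,C} for internal waves, see also \cite{DZ}. Our construction of the escape function adapts an argument from Ma\~n\'e's theory of quasi-Anosov systems \cite{M}. A nondegeneracy condition on closed asymptotic curves was used by Han and Khuri \cite{HK} for the isometric rigidity of tight surfaces. Ruled bands carrying compactly supported infinitesimal bendings were found by Ghomi, Qiu, Raffaelli and Zhang \cite{GQRZ}, and the case $h^2$ of Theorem~\ref{th4} is essentially their construction.

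\section{Preliminaries}

Let $M\subset\R^3$ be an oriented embedded $C^\infty$ surface with unit normal $n$, Levi-Civita connection $D$, second fundamental form $\Pi(v,v')=dn(v)\cdot v'$ and Gaussian curvature $K_G$. The mid-surface $S\subset M$ is open and connected and has compact closure. It is either a closed surface or a Lipschitz domain. The shell is
\[
\Omega_h=\{x+tn(x):x\in S,\ |t|<h/2\},
\]
where $h$ is always small. Constants $c,C>0$ are independent of $h$, and $f\simeq g$ means $cg\le f\le Cg$. If $\partial S\ne\emptyset$, we regard a neighbourhood of $\Sb$ as part of an abstract closed surface $\Mh$, to which the metric and $\Pi$ are extended smoothly. Otherwise $\Mh=S$. We write $\|\cdot\|_s$ for the $H^s$ norm on $S$ or $\Mh$, and $\|\cdot\|=\|\cdot\|_0$.

A displacement of $S$ is written $y=W+wn$ with $W$ tangential. Its strain is
\[
\Up(y)=\sym DW+w\Pi,\qquad\text{that is,}\qquad \Up(y)(v,v)=dy(v)\cdot v.
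\]
The operator $\sym D$ is overdetermined elliptic, and Korn's second inequality on $S$ gives
\begin{equation}\label{2.1}
\|W\|_1\le C(\|\Up(y)\|+\|y\|).
\end{equation}
For a symmetric tensor $T$ put $\cof T=(\tr T)I-T$, and define
\[
Lw=-\dv\big((\cof\Pi)Dw\big),\qquad p(x,\xi)=(\cof\Pi)(\xi,\xi).
\]
The operator $L$ is symmetric, with principal symbol $p$. The Codazzi equations say that $\dv\cof\Pi=0$, and the Ricci identity gives $\dv\dv\sym DW=\Delta\dv W+\dv(K_GW)$. Hence all distributions $W,w$ supported in $\Sb$ satisfy
\begin{equation}\label{2.2}
Lw=-\dv\dv\cof\Up(y)-\dv(K_GW).
\end{equation}

Let $H_p=\partial_\xi p\cdot\partial_x-\partial_xp\cdot\partial_\xi$. The flow of $|\xi|^{-1}H_p$ on $T^*\Mh\setminus0$ is complete and commutes with positive dilations of $\xi$, and $\log|\xi|$ is uniformly Lipschitz along it. A \emph{ray} is an orbit $(x(t),\xi(t))$ of this flow on which $p=0$. A ray is \emph{confined} if $x(t)\in\Sb$ for all $t\in\R$. It is \emph{trapped} if it is confined and $\sup_t|\xi(t)|<\infty$.

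Where $K_G<0$, the asymptotic curves form two transversal foliations. Near a point, or near a closed asymptotic curve $\Gamma$, we use coordinates $(s,z)$ in which the asymptotic directions are
\[
X=\partial_s+f(s,z)\partial_z,\qquad Y=\partial_z.
\]
Near a point we may take $f=0$. Near $\Gamma$ we take $s\in\R/\mathbb Z$ and $\Gamma=\{z=0\}$. After multiplying $z$ by a positive function of $s$, we have
\begin{equation}\label{2.3}
f=\mu z+O(z^2),\qquad \mu=\text{const}.
\end{equation}
The return map $P$ of $z'=f(s,z)$ has $P'(0)=e^\mu$. We call $\Gamma$ \emph{hyperbolic} if $P'(0)\ne1$.

Write $D_XX=\gamma_1X+\gamma_2Y$ and $D_YY=\gamma_3X+\gamma_4Y$, and set
\[
m=|\Pi(X,Y)|^{1/2}|X\times Y|^{1/2},\qquad \alpha=m^{-1}W\cdot X,\qquad\beta=W\cdot Y.
\]
Let $\gamma$ be the $Y$-component of $D_YX$, and note that $[X,Y]=-f_zY$. The Codazzi equation $(D_X\Pi)(Y,X)=(D_Y\Pi)(X,X)$ gives $X\log|\Pi(X,Y)|=\gamma_1-\gamma-f_z$. Also $X\log|X\times Y|=\gamma_1+\gamma-f_z$. Thus $\gamma_1=X\log m+f_z$, and therefore
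\begin{equation}\label{2.4}
\begin{aligned}
\Up(X,X)&=m(X\alpha-f_z\alpha)-\gamma_2\beta,\\
\Up(Y,Y)&=\beta_z-\gamma_3m\alpha-\gamma_4\beta,\\
2\Up(X,Y)&=(m\alpha)_z+X\beta-W\cdot(D_XY+D_YX)+2w\Pi(X,Y).
\end{aligned}
\end{equation}

\section{Main results}

We first fix the boundary conditions. If $\partial S\ne\emptyset$, let $V_h$ be the space of fields $u\in H^1(\Omega_h;\R^3)$ vanishing on the thin face, that is, over $\partial S$. Let $V_h^\tau\supset V_h$ be the space in which only the tangential part $u-(u\cdot n)n$ vanishes there, as in \cite{H}. The best constants in \eqref{1.1} on these spaces are $K(h)$ and $K^\tau(h)$, so $K^\tau(h)\le K(h)$. If $S$ is closed, let $V_h=H^1(\Omega_h;\R^3)$, and define $K(h)$ with $\|\nabla u\|$ replaced by $\min_A\|\nabla u-A\|$, the minimum being over constant skew matrices. The infinitesimal bendings form the space
\[
\N=\{y\in H^1_0(S;\R^3):\Up(y)=0\}.
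\]
We call $S$ \emph{infinitesimally rigid} if $\N=\{0\}$ or, for closed $S$, if $\N$ consists of the infinitesimal rigid motions.

\begin{theorem}[Korn's first inequality]\label{th1}
Assume that $S$ has no trapped ray. Then $\N$ is a finite-dimensional space of smooth fields, and the following hold.
\begin{itemize}
\item[(i)] If $S$ is infinitesimally rigid, then $K(h)\ge ch^{4/3}$. If moreover $K_G<0$ somewhere in $S$, then $K(h)\simeq h^{4/3}$.
\item[(ii)] If $S$ is not infinitesimally rigid, then $K(h)\simeq h^2$.
\item[(iii)] If $\partial S\neq\emptyset$, and $S$ is infinitesimally rigid and has no confined ray, then also $K^\tau(h)\ge ch^{4/3}$.
\end{itemize}
\end{theorem}

\begin{theorem}[Negative curvature]\label{th2}
Assume that $K_G<0$ on $\Sb$.
\begin{itemize}
\item[(i)] If all closed asymptotic curves in $\Sb$ are hyperbolic, then there is no trapped ray. If $\Sb$ contains no closed asymptotic curve, then there is no confined ray.
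\item[(ii)] If $\Sb$ is a disc or an annulus, and all closed asymptotic curves in $\Sb$ are hyperbolic, then $S$ is infinitesimally rigid.
\item[(iii)] If $S$ contains a one-sided neighbourhood of a non-hyperbolic closed asymptotic curve, then $ch^2\le K(h)\le Ch^{3/2}$.
\end{itemize}
\end{theorem}

A negatively curved disc contains no closed asymptotic curve, since such a curve would enclose a singularity of a line field. The two theorems therefore give the following.

\begin{corollary}[The $h^{4/3}$ law]\label{cor}
Assume that $K_G<0$ on $\Sb$, and that $\partial S$ touches no closed asymptotic curve in $\Sb$ from both sides. Then $K(h)\simeq h^{4/3}$ if and only if $S$ is infinitesimally rigid and all closed asymptotic curves in $\Sb$ are hyperbolic. Otherwise $ch^2\le K(h)\le Ch^{3/2}$. For an annulus the rigidity condition may be omitted. For a disc, and for an annulus without closed asymptotic curves, always $K(h)\simeq K^\tau(h)\simeq h^{4/3}$.
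\end{corollary}

The last sentence includes the smooth negatively curved vase-like shells of \cite{H}, because their longitudinal coordinate is strictly monotone along every asymptotic curve.

\begin{theorem}[The torus]\label{th3}
Let $S$ be a torus of revolution whose profile is a simple closed curve of positive curvature. Then $K(h)\simeq h^{4/3}$.
\end{theorem}

\begin{theorem}[Three exponents]\label{th4}
Let $S=\{\Br(s)+z\Bg(s):s\in\R/\mathbb Z,\ |z|<z_0\}$ be a negatively curved ruled annulus whose core $\Br$ is an asymptotic curve, with $z_0$ sufficiently small. Then the return map $P$ of the core is a M\"obius transformation, and
\[
K(h)\simeq\begin{cases}h^{4/3}&\text{if }P'(0)\ne1,\\ h^{3/2}&\text{if }P'(0)=1\text{ and }P\ne\mathrm{id},\\ h^2&\text{if }P=\mathrm{id}.\end{cases}
\]
All three cases occur for real-analytic annuli with a common core that are arbitrarily close to one another in $C^\infty$.
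\end{theorem}

\begin{remark}\rm
Three points are not settled here. We do not treat non-hyperbolic closed curves that $\partial S$ touches from both sides. We do not know whether Theorem~\ref{th2}(ii) holds for other topological types. When the curvature changes sign, we do not claim that the absence of trapped rays is necessary. Note also that our surfaces are $C^\infty$, while \cite{H} assumes $C^3$.
\end{remark}

\section{The mid-surface inequalities}

Let $\Sigma=\{(x,\xi):x\in\Sb,\ \xi\ne0,\ p(x,\xi)=0\}$. The first step is to find an escape function.

\begin{lemma}\label{escape}
If there is no trapped ray, then there is a real $a\in C^\infty(T^*\Mh\setminus0)$, positively homogeneous of degree one, with $H_pa>0$ on $\Sigma$.
\end{lemma}

\begin{proof}
Let $(x(t),\xi(t))$ be the orbit starting at a point $\rho$. There is $T_0\ge1$ with the following property: if $\rho\in\Sigma$ and $x(t)\in\Sb$ for $|t|\le T_0$, then $|\xi(t)|\ge2|\xi(0)|$ for some $|t|\le T_0$. Otherwise a limit of counterexamples with $|\xi(0)|=1$ would be a trapped ray.

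Let $T=kT_0$. By iteration, if $x(t)\in\Sb$ for $|t|\le T$, then $|\xi(t)|\ge2^k|\xi(0)|$ for some $|t|\le T$. Since $\log|\xi|$ is Lipschitz, it follows that $\int_{-T}^T|\xi(t)|\,dt\ge c2^k|\xi(0)|$. Fix $k$ with $c2^k>2T$.

Take $0\le\psi\in C^\infty(\Mh)$ with zero set $\Sb$, and put
\[
N_\lambda(\rho,t)=|\xi(t)|\exp\Big(\lambda\Big|\int_0^t\psi(x(s))\,ds\Big|\Big).
\]
For each $\rho\in\Sigma$ and all large $\lambda$ we have
\begin{equation}\label{4.1}
\int_{-T}^TN_\lambda(\rho,t)\,dt>2T|\xi(0)|.
\end{equation}
Indeed, either the orbit stays over $\Sb$ for $|t|\le T$, or the integral tends to infinity with $\lambda$. The integral is monotone in $\lambda$, so by compactness and homogeneity one $\lambda$ serves for all $\rho\in\Sigma$. Define
\[
a(\rho)=\int_{-T}^T\operatorname{sgn}(t)\Big(1-\frac{|t|}T\Big)N_\lambda(\rho,t)\,dt.
\]
Over $\Sb$ we have $\psi(x(0))=0$, so the derivative of $N_\lambda(\cdot,t)$ along the flow equals $\partial_tN_\lambda$. Integration by parts gives $|\xi|^{-1}H_pa=T^{-1}\int_{-T}^TN_\lambda\,dt-2|\xi|$. This is positive on $\Sigma$ by \eqref{4.1}.
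\end{proof}

We use the standard symbol classes $S^k=S^k_{1,0}$ and operator classes $\Psi^k$ on $\Mh$ \cite[Section 18.1]{Ho}, with a quantization satisfying $\Op(1)=I$. Let $J_\delta=\Op(\phi(\delta|\xi|))$ for $0<\delta\le1$, where $\phi\in C_c^\infty(\R)$ equals $1$ near $0$. The families $J_\delta$, $\delta^2J_\delta$ and $\delta^{-1}(I-J_\delta)$ are bounded in $\Psi^0$, $\Psi^{-2}$ and $\Psi^1$, respectively. Hence
\begin{equation}\label{4.2}
\begin{gathered}
\|J_\delta v\|\le C\min(\|v\|,\delta^{-2}\|v\|_{-2}),\\
\|[L,J_\delta]v\|+\|(I-J_\delta)v\|_1\le C\min(\|v\|_1,\delta\|v\|_2).
\end{gathered}
\end{equation}
The following lemma replaces the Korn--Poincar\'e inequality.

\begin{lemma}\label{key}
Assume that there is no trapped ray.
\begin{itemize}
\item[(i)] There is $\chi\in C^\infty(\Mh)$, vanishing near $\Sb$, such that every $v\in H^1(\Mh)$ with $Lv\in L^2$ satisfies
\begin{equation}\label{4.3}
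\|v\|_1\le C(\|Lv\|+\|\chi v\|_1+\|v\|).
\end{equation}
\item[(ii)] The space $\N$ is finite-dimensional, and its elements, extended by zero, are smooth.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{Step 1: The commutator estimate.} Cut off $a$ in $|\xi|<1$, and let $\mathcal A$ be the symmetric part of $\Op(a)$. Choose $c_0>0$ so that the conic set $\mathcal O=\{H_pa>2c_0|\xi|^2\}$ contains $\Sigma$. Choose $\chi$ vanishing near $\Sb$ and positive on the projection of $\{p=0\}\setminus\mathcal O$. Let $b$ range over a bounded set of real symbols in $S^1$ satisfying
\begin{equation}\label{4.4}
2ab\ge-c_0|\xi|^2\quad\text{on }\mathcal O\cap\{|\xi|\ge1\},
\end{equation}
and put $\mathcal B=\Op(b)$. We prove \eqref{4.3} with $L+i\mathcal B$ in place of $L$, uniformly in $b$. Part (i) is the case $b=0$.

For large $C_1$ and all $|\xi|\ge1$ we have
\[
H_pa+2ab+C_1(p^2|\xi|^{-2}+\chi^2|\xi|^2)\ge c|\xi|^2.
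\]
For smooth $v$ and $g=(L+i\mathcal B)v$, the symmetry of $L$ gives
\[
2\operatorname{Im}(g,\mathcal Av)=\operatorname{Re}\big((i[L,\mathcal A]+2\mathcal A\mathcal B)v,v\big).
\]
The operator on the right has principal symbol $H_pa+2ab$. G\aa rding's inequality therefore yields
\[
c\|v\|_1^2\le C\big(\|g\|\|v\|_1+\|Lv\|_{-1}^2+\|\chi v\|_1^2+\|v\|^2\big).
\]
Since $\|Lv\|_{-1}\le C(\|g\|+\|v\|)$, the claim follows for smooth $v$. If only $v\in H^1$ and $g\in L^2$, apply it to $J_\delta v$. The commutators $[L+i\mathcal B,J_\delta]$ are uniformly bounded from $H^1$ to $L^2$ and tend to zero on smooth functions, so we may let $\delta\to0$.

\textbf{Step 2: Regularity.} \textit{If $k\ge1$, $w\in H^k(\Mh)$ is supported in $\Sb$, and $Lw\in H^k$, then $w\in H^{k+1}$.} For $0<\eps\le1$ set
\[
\varrho=(1+a^2+\kappa|\xi|^2)^{1/2},\qquad q_\eps=\frac{\varrho^k}{1+\eps\varrho},\qquad
b_\eps=\frac{H_pq_\eps}{q_\eps}=\Big(k-\frac{\eps\varrho}{1+\eps\varrho}\Big)\frac{H_p\varrho}\varrho.
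\]
Since $\varrho^2\ge2\sqrt\kappa\,|a||\xi|$, on $\mathcal O\cap\{|\xi|\ge1\}$ we have
\[
a\frac{H_p\varrho}\varrho=\frac{a^2H_pa+\frac\kappa2aH_p|\xi|^2}{\varrho^2}\ge-C\sqrt\kappa\,|\xi|^2.
\]
Fix $\kappa>0$ so small that every $b_\eps$ satisfies \eqref{4.4}. The symbols $b_\eps$ are bounded in $S^1$. The symbols $q_\eps$ are bounded in $S^k$, and each of them lies in $S^{k-1}$. Thus $v_\eps=\Op(q_\eps)w\in H^1$, and by the symbol calculus
\[
(L+i\Op(b_\eps))v_\eps=\Op(q_\eps)Lw+R_\eps w,
\]
with $R_\eps$ bounded in $\Psi^k$. The right-hand side and $v_\eps$ are bounded in $L^2$. By pseudolocality, $\chi v_\eps$ is bounded in $H^1$. So $v_\eps$ is bounded in $H^1$ by Step 1. Letting $\eps\to0$ gives $\Op(\varrho^k)w\in H^1$, and hence $w\in H^{k+1}$.

\textbf{Step 3: The bendings.} Let $y\in\N$ and suppose $w\in H^k$, $k\ge1$. Then $W\in H^{k+1}$, because $\sym DW=-w\Pi$. By \eqref{2.2}, $Lw\in H^k$, so $w\in H^{k+1}$. Thus $y$ is smooth. Finally \eqref{2.1}, \eqref{2.2} and \eqref{4.3} give $\|y\|_1\le C\|y\|$ on $\N$, so $\dim\N<\infty$.
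\end{proof}

When every ray leaves $\Sb$, the Korn--Poincar\'e inequality itself is available.

\begin{lemma}\label{KP}
Assume that $\partial S\ne\emptyset$, that $\N=\{0\}$ and that there is no confined ray. If $y\in H^1(S;\R^3)$ and $W=0$ on $\partial S$, then
\[
\|W\|\le C\|\Up(y)\|,\qquad\|w\|^2\le C\|\Up(y)\|\|w\|_1.
\]
\end{lemma}

\begin{proof}
We use the propagation of singularities \cite[Theorems 18.1.31 and 26.1.4]{Ho}: if $Lv\in H^{s-1}$, then $v$ is microlocally in $H^s$ off $\{p=0\}$, and the set of points of $\{p=0\}$ where it is microlocally in $H^s$ is a union of rays. Every ray leaves $\Sb$. Hence, if $v$ is supported in $\Sb$, then $Lv\in H^{s-1}$ implies $v\in H^s$.

Consider the Banach space of pairs $(W,w)\in H^{-1}(\Mh)\times H^{-2}(\Mh)$ supported in $\Sb$ for which $\Up\in L^2$. For such a pair \eqref{2.2} gives $Lw\in H^{-2}$. So $w\in H^{-1}$, and then $W\in L^2$. By the closed graph theorem,
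\[
\|W\|+\|w\|_{-1}\le C(\|\Up\|+\|W\|_{-1}+\|w\|_{-2}).
\]
If $\Up=0$, iterating this argument shows that the pair is smooth, so it lies in $\N$ and vanishes. By compactness, the last two terms can therefore be omitted.

For $y$ as in the lemma, the zero extension of $(W,w)$ belongs to this space, and its strain is the zero extension of $\Up(y)$. This proves the first inequality. Pairing the zero extension of $w$ with an $H^1$ extension of $w$ proves the second.
\end{proof}

We now verify the hypotheses for negatively curved surfaces and for the torus.

\begin{proof}[Proof of Theorem~\ref{th2}(i)]
Note that $\partial S\neq\emptyset$, since a closed surface has points of positive curvature. On a finite cover of a neighbourhood of $\Sb$, the asymptotic directions are given by nonvanishing vector fields $X,Y$, and $p$ is a nonzero multiple of $\xi(X)\xi(Y)$. Up to a bounded change of time, a ray is therefore an orbit of the cotangent lift of the flow of $\pm X$ (say), with $\xi(X)=0$.

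By Schwartz's theorem \cite{S}, a compact minimal set of a smooth flow on a surface is a fixed point, a periodic orbit or a whole torus. Hence the projection of a confined ray accumulates, as $t\to+\infty$, on a periodic orbit $\Gamma$ over $\Sb$. This proves the second assertion.

Suppose that $\Gamma$ is hyperbolic. Each return to a transversal multiplies $\xi$ by the reciprocal of the derivative of the return map. If the ray lies over $\Gamma$, then $|\xi|$ is unbounded in one time direction. Otherwise $\Gamma$ is attracting, the projection converges to it, and the factors tend to $1/P'(0)>1$. In neither case is the ray trapped.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}(ii)]
Let $0\ne y\in\N$. It is smooth by part (i) and Lemma~\ref{key}, and $F=\operatorname{supp}W$ is not empty. Enlarge $S$ slightly to an open negatively curved disc or annulus $\mathcal U$. Pass to a finite cover on which the asymptotic fields $X,Y$ are globally defined, and identify it with $\R^2$ or $\R^2\setminus\{0\}$. In Steps 1 and 2, distances and angles refer to this plane.

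\textbf{Step 1: Enclosing the support.} The first two lines of \eqref{2.4} form a strictly hyperbolic system for $(\alpha,\beta)$. By uniqueness in its non-characteristic Cauchy problem, a small disc that touches $F$ from outside is tangent to $X$ or $Y$ at each point of contact.

Let $0<\eta\ll\eps$. Take a finite $\eta$-net in $F$, and let $G_\eps$ be a union of closed discs centred at its points, with radii in $[\eps,\eps+\eta]$ and boundary circles in general position. If $x'\in\partial G_\eps$ lies on the circle centred at $x$, then $|x'-x|\le\operatorname{dist}(x',F)+2\eta$. As $\eta\to0$, such pairs accumulate only at pairs in which $x$ is a point of $F$ nearest to $x'$. So for small $\eta$, the tangent to each arc of $\partial G_\eps$ makes an angle $O(\eps)$ with one of the four directions $\pm X,\pm Y$. We label the arc by that direction.

Orient $\partial G_\eps$ with $G_\eps$ on the left. At every corner the tangent turns to the right, so the label stays fixed or moves clockwise. Hence along each boundary curve the rotation number of the tangent relative to $X$ is nonpositive, and it is zero only if the label is constant.

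Take a component of $G_\eps$ and fill the holes that are discs in $\mathcal U$. The result is a disc, or an annulus around the origin. By the Poincar\'e--Hopf theorem, the rotation numbers of its boundary curves add up to $1$ or $0$, respectively. Thus it is an annulus, and its boundary curves have constant labels. In particular $\mathcal U$ is not a disc, and the components of $G_\eps$ are nested. Let $\Gamma_\eps$ be the outermost boundary curve. It encloses $F$.

\textbf{Step 2: The limit curve.} Along a sequence $\eps\to0$, the curves $\Gamma_\eps$ have the same label, say $X$, and converge in the Hausdorff distance to a compact subset of $F$. This subset is invariant under the flow of $X$. By the Poincar\'e--Bendixson theorem it contains a closed orbit $\Gamma$, which is hyperbolic by assumption. So $\Gamma$ has arbitrarily thin annular neighbourhoods whose boundary $X$ crosses transversally, either always inwards or always outwards. For small $\eps$, the closed curve $\Gamma_\eps$ meets such a neighbourhood and can cross its boundary in one direction only. It is therefore contained in it. Hence $W=0$ outside $\Gamma$.

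\textbf{Step 3: Crossing the limit curve.} Choose the signs of $s$ and $z$ in \eqref{2.3} so that $\mu>0$ and $W=0$ for $z<0$. Then $\alpha,\beta$ vanish to infinite order at $z=0$. On a strip $0<z<z_1$ we have $f\ge\mu z/2$, and \eqref{2.4} gives $|X\alpha|+|\beta_z|\le C(|\alpha|+|\beta|)$. Integrate by parts on this strip; the boundary terms at $z_1$ are nonnegative. For $\tau>0$ we get
\[
\iint z^{-\tau}\Big[\Big(\frac{\tau f}z-f_z\Big)\alpha^2+\frac\tau z\beta^2\Big]
\le2\iint z^{-\tau}(\alpha X\alpha+\beta\beta_z)\le C\iint z^{-\tau}(\alpha^2+\beta^2).
\]
For large $\tau$ this forces $W=0$ near $\Gamma$, which contradicts $\Gamma\subset F$.
\end{proof}

\begin{lemma}\label{torus}
The torus of Theorem~\ref{th3} has no trapped ray and is infinitesimally rigid.
\end{lemma}

\begin{proof}
Let $(r(s),z(s))$ be the profile, parametrized counterclockwise by arclength, with curvature $\kappa>0$. The function $z'$ has two zeros, both simple. With $\vartheta$ the angle of rotation and $n$ the outward normal,
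\[
p=\frac{z'}r\,\xi_s^2+\frac\kappa{r^2}\,\xi_\vartheta^2,
\]
and $\xi_\vartheta$ is constant on rays. If $\xi_\vartheta=0$, then $z'=0$ on the ray and $\dot\xi_s=-(z''/r)|\xi_s|$, so $\xi$ is unbounded. If $\xi_\vartheta\ne0$ and $\xi$ is bounded, then $p=0$ bounds both $|z'|$ and $|\dot s|=2|z'\xi_s|/(r|\xi|)$ from below. This is impossible, since $s$ would reach a zero of $z'$.

By Lemma~\ref{key}, all bendings are smooth. Their triviality is classical, see \cite{MR}, and we recall a proof. A Fourier mode $(Ue_r+Ve_\vartheta+Ze_3)e^{ik\vartheta}$ has zero strain if and only if
\[
U=-ikV,\qquad r'U'+z'Z'=0,\qquad rV'+(k^2-1)r'V+ikz'Z=0.
\]
For $k=0$ this gives $Z=c_1$, $V=c_2r$. For $k=\pm1$ it gives $ikZ=c_1r$, $V=c_2-c_1z$. These six dimensions are the rigid motions.

Let $|k|\ge2$. At the zeros of $z'$ the equations give $V'=0$ and then $V=0$. On the outer half of the profile, with $z$ as the variable, they give $rV_{zz}+(k^2-1)r_{zz}V=0$, where $r_{zz}<0$. By the maximum principle $V=0$ there, and so $Z=0$ there. Thus $(V,Z)$ vanishes to infinite order at a zero $s_0$ of $z'$. The equations also give $|(V,Z)'|\le C|(V,Z)|/|s-s_0|$ near $s_0$. Hence $(V,Z)=0$ near $s_0$, and then on the whole inner half.
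\end{proof}

It remains to treat the ruled annuli of Theorem~\ref{th4}. One asymptotic family consists of the rulings, so $\gamma_3=0$. The other satisfies
\begin{equation}\label{4.5}
2\det(\Bg',\Br',\Bg)\,z'+\det(\Br''+z\Bg'',\Br'+z\Bg',\Bg)=0,
\end{equation}
and $K_G<0$ means that $\det(\Bg',\Br',\Bg)\neq0$. This is a Riccati equation with the solution $z=0$, so $P$ is a M\"obius transformation fixing $0$. If $P'(0)=1$, the normalization \eqref{2.3} gives $f=f_2(s)z^2$. Let $\nu$ be the mean of $f_2$. As $z_0$ is small, we may replace $1/z$ by $1/z+\int_0^s(f_2-\nu)$, after which
\begin{equation}\label{4.6}
f=\nu z^2,\qquad\gamma_3=0,\qquad P(z)=z/(1-\nu z).
\end{equation}

\begin{lemma}\label{para}
If \eqref{4.6} holds with $\nu\ne0$, then $\|W\|^2\le C\|\Up(y)\|\|W\|_1$ for all $y\in H^1_0(S;\R^3)$.
\end{lemma}

\begin{proof}
Integrating the second line of \eqref{2.4} along the rulings gives $\|\beta\|\le C\|\Up\|$. By the first line, $g=\alpha_s+\nu z^2\alpha_z-2\nu z\alpha$ then satisfies $\|g\|\le C\|\Up\|$. Integration by parts gives
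\[
\iint z\alpha g\,ds\,dz=-\frac{7\nu}2\iint z^2\alpha^2\,ds\,dz,\qquad
\iint\alpha^2\,ds\,dz=-2\iint z\alpha\alpha_z\,ds\,dz.
\]
The first identity gives $\|z\alpha\|\le C\|\Up\|$, and the second then gives $\|\alpha\|^2\le C\|\Up\|\|W\|_1$.
\end{proof}

\section{Ansatz-free lower bounds}

For $u\in H^1(\Omega_h;\R^3)$ define
\[
E=h^{-1/2}\|e(u)\|_{L^2(\Omega_h)},\qquad y(x)=W+wn=\frac1h\int_{-h/2}^{h/2}u(x+tn(x))\,dt.
\]
The next lemma is the usual local approximation by rigid motions \cite{FJM,LM}. Inequality \eqref{5.3} is a form of the Korn interpolation inequality of \cite{GH1,H}.

\begin{lemma}\label{reduce}
There are one-forms $\theta,\zeta$ on $S$ and a constant $\ell_0>0$ such that
\begin{gather}
\|\Up(y)\|\le CE,\qquad h^{-1/2}\|\nabla u\|_{L^2(\Omega_h)}\le C(\|y\|_1+E),\label{5.1}\\
dw=\theta+\zeta,\qquad\|\theta\|_1\le C(E/h+\|y\|_1),\qquad\|\zeta\|\le CE,\label{5.2}\\
\|y\|_1\le C(\ell^{-1}\|y\|+\ell E/h)\qquad\text{for }h\le\ell\le\ell_0.\label{5.3}
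\end{gather}
If $u\in V_h$, then \eqref{5.2} holds on $\Mh$ for the zero extension of $y$. Moreover, $K(h)\ge ch^2$.
\end{lemma}

\begin{proof}
Cover $S$ by cells $S_j$ of size $h$ with bounded overlap, such that the parts of $\Omega_h$ above them are uniformly bi-Lipschitz to cubes of side $h$. Take a subordinate partition of unity with $|d\varphi_j|\le C/h$, such that $|S_i\cap S_j|\ge ch^2$ whenever the supports of $\varphi_i,\varphi_j$ meet. Let $A_j$ be the mean of the skew part of $\nabla u$ above $S_j$, and put $A=\sum\varphi_jA_j$. Korn's inequality above each cell, and comparison of neighbouring $A_j$, give
\begin{equation}\label{5.4}
h^{-1/2}\|\nabla u-A\|_{L^2(\Omega_h)}+h\|dA\|\le CE.
\end{equation}
We have $dy(v)=h^{-1}\int\nabla u\,(v+t\,dn(v))\,dt$ and $\int t\,dt=0$. Therefore $\|dy-A|_{TS}\|\le CE$. A skew matrix is controlled by its restriction to a plane, so \eqref{5.1} follows. Since $dw(v)=n\cdot dy(v)+\Pi(W,v)$, we obtain \eqref{5.2} with $\theta(v)=n\cdot Av+\Pi(W,v)$.

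If $u\in V_h$ and $\partial S\neq\emptyset$, apply this construction to the zero extension of $u$ over a slightly larger domain. Then $A=0$ outside a $Ch$-neighbourhood of $\Sb$, so \eqref{5.2} holds on $\Mh$. Poincar\'e's inequality for $A$ and \eqref{5.4} give $K(h)\ge ch^2$; for closed $S$ one subtracts the mean of $A$.

To prove \eqref{5.3}, cover $S$ in the same way by cells $Q$ of size $\ell$. Let $\bar\theta$ be the mean of $\theta$ on $Q$ in local coordinates. Testing $dw$ against a bump function in $Q$ gives
\[
\|\bar\theta\|_{L^2(Q)}\le C\big(\ell^{-1}\|w\|_{L^2(Q)}+\|dw-\bar\theta\|_{L^2(Q)}\big).
\]
By Poincar\'e's inequality and summation, $\|dw\|\le C(\ell^{-1}\|w\|+\ell\|\theta\|_1+\|\zeta\|)$. Combine this with \eqref{2.1} and \eqref{5.2}, and absorb the term $C\ell\|y\|_1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{th1}(i)]
Let $u\in V_h$. If $S$ is closed, subtract a rigid motion so that $y$ is $L^2$-orthogonal to the rigid motions. By \eqref{5.2}, on $\Mh$ we have $w=w_1+w_2$, where
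\[
w_1=(1-\Delta)^{-1}(w-\dv\theta),\qquad w_2=-(1-\Delta)^{-1}\dv\zeta.
\]
These satisfy $\|w_1\|_2\le C(E/h+\|y\|_1)$ and $\|w_2\|_1\le CE$. Hence \eqref{4.2} gives
\[
\|[L,J_\delta]w\|+\|(I-J_\delta)w\|_1\le C(\delta E/h+\delta\|y\|_1+E).
\]
By \eqref{2.1}, \eqref{2.2} and \eqref{4.2},
\[
\|J_\delta Lw\|\le C(\delta^{-2}E+\|y\|).
\]
By pseudolocality, $\|\chi J_\delta w\|_1\le C\|w\|$. Apply \eqref{4.3} to $v=J_\delta w$, and use \eqref{2.1} once more. This yields
\[
\|y\|_1\le C(\delta^{-2}E+\delta E/h+\delta\|y\|_1+\|y\|).
\]
With $\delta=h^{1/3}$ we obtain
\begin{equation}\label{5.5}
\|y\|_1\le C(h^{-2/3}E+\|y\|).
\end{equation}
For every $\eta>0$ there is $C_\eta$ such that $\|y\|\le\eta\|y\|_1+C_\eta\|\Up(y)\|$ for all $y\in H^1_0$ normalized as above. Otherwise a sequence with $\|y_j\|=1$, bounded in $H^1$ and with $\Up(y_j)\to0$, would have a limit contradicting infinitesimal rigidity. Thus the last term in \eqref{5.5} can be omitted, and \eqref{5.1} gives $\|\nabla u\|^2\le Ch^{-4/3}\|e(u)\|^2$.
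\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}(iii)]
If $u\in V_h^\tau$, then $W=0$ on $\partial S$. Lemma~\ref{KP} gives $\|y\|^2\le CE\|y\|_1$. Taking $\ell=h^{1/3}$ in \eqref{5.3}, we get $\|y\|_1\le Ch^{-2/3}E$, and \eqref{5.1} completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{th4}]
If $P'(0)\ne1$, then the M\"obius map $P$ has exactly one other fixed point on the projective line, and its multiplier is $1/P'(0)$. So all closed asymptotic curves are hyperbolic, and Theorems~\ref{th1} and \ref{th2} apply. The case $P=\mathrm{id}$ is covered by Lemma~\ref{reduce}.

Now let \eqref{4.6} hold with $\nu\ne0$, and let $u\in V_h$. Multiply the identity $w|\Pi|^2=\langle\Up-DW,\Pi\rangle$ by $w$ and integrate by parts. This gives $\|y\|^2\le C(E+\|W\|)\|y\|_1$. Lemma~\ref{para} and \eqref{2.1} give $\|W\|^2\le CE(E+\|y\|)$. If $E\le\|y\|$, these two bounds imply
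\[
\|y\|\le CE^{1/3}\|y\|_1^{2/3}.
\]
If $E>\|y\|$, this inequality is trivial. Taking $\ell=h^{1/4}$ in \eqref{5.3}, we get $\|y\|_1\le Ch^{-3/4}E$. Hence $K(h)\ge ch^{3/2}$.
\end{proof}

\section{The Ans\"atze}

We now prove the upper bounds, which completes the proofs of all the theorems. Let $y$ be smooth and supported in $\Sb$. Consider the Kirchhoff displacement $u(x+tn)=y(x)+tb(x)$, where $b$ is the tangent field with $b\cdot v=\Pi(W,v)-dw(v)$. Then $u\in V_h$, the mean of $u$ in $t$ is $y$, and $|e(u)|\le|\Up(y)|+Ch(|dy|+|db|)$. Therefore
\begin{equation}\label{6.1}
K(h)\le C\,\frac{\|\Up(y)\|^2+h^2(\|w\|_2^2+\|W\|_1^2)}{\|dy\|^2}.
\end{equation}
For closed $S$ the denominator is $\min_A\|dy-A\|^2$, which is comparable to $\|dy\|^2$ if $y$ vanishes on a fixed open set. Applying \eqref{6.1} to a nontrivial element of $\N$, together with Lemmas~\ref{key} and \ref{reduce}, proves Theorem~\ref{th1}(ii).

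In the next three cases we prescribe $\alpha,\beta$, and define $w$ by setting $\Up(X,Y)=0$ in \eqref{2.4}. We fix $0\ne\phi\in C_c^\infty(1,2)$.

\medskip\noindent\textbf{The case of a point with $K_G<0$.} This is a variant of the Ansatz of Tovstik and Smirnov \cite{TS} used in \cite{H}. In local coordinates with $f=0$, take $\alpha=\varphi(s)\phi'(z/\delta)$ and $\beta=0$, where $\varphi$ is a bump function. Then $\Up=O(1)$, the support has area of order $\delta$, and
\[
w=-\frac{m\,\varphi(s)}{2\delta\,\Pi(X,Y)}\,\phi''(z/\delta)+O(1).
\]
Each derivative of the remainder costs at most a factor $C/\delta$. Consequently
\begin{equation}\label{6.2}
\|dy\|^2\ge c\delta^{-3},\qquad\|w\|_2^2+\|W\|_1^2\le C\delta^{-5}.
\end{equation}
So $K(h)\le C(\delta^4+h^2\delta^{-2})$, and $\delta=h^{1/3}$ gives $K(h)\le Ch^{4/3}$. This finishes the proof of Theorem~\ref{th1}. By Lemma~\ref{torus}, Theorem~\ref{th3} follows.

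\medskip\noindent\textbf{The case of a non-hyperbolic closed curve.} Now $f=O(z^2)$, and we may assume that $S$ contains a strip $0<z<z_1$. Take
\[
\alpha=\phi'(z/\delta),\qquad\beta=\delta\,(\gamma_3m)(s,0)\,\phi(z/\delta).
\]
On the support we have $f=O(\delta^2)$ and $f_z=O(\delta)$. By \eqref{2.4},
\begin{align*}
\Up(X,X)&=m(\delta^{-1}f\phi''-f_z\phi')-\gamma_2\beta=O(\delta),\\
\Up(Y,Y)&=\big((\gamma_3m)(s,0)-(\gamma_3m)(s,z)\big)\phi'-\gamma_4\beta=O(\delta).
\end{align*}
Thus $\|\Up\|^2\le C\delta^3$, while \eqref{6.2} holds as before. So $K(h)\le C(\delta^6+h^2\delta^{-2})$, and $\delta=h^{1/4}$ gives $K(h)\le Ch^{3/2}$. This proves Theorem~\ref{th2}(iii) and the upper bound in the second case of Theorem~\ref{th4}.

\medskip\noindent\textbf{The case of a ruled annulus with $P=\mathrm{id}$.} By \eqref{4.6}, $f=0$ and $\gamma_3=0$. For a fixed small $\delta$, the choice $\alpha=\phi(z/\delta)$, $\beta=0$ gives $\Up(y)=0$. These are the bendings of \cite{GQRZ}. By \eqref{6.1}, $K(h)\le Ch^2$.

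\medskip\noindent\textbf{Existence of the three annuli.} For a large integer $N$, consider the simple closed curve
\[
\Br=\Big((N+\cos\varphi)\cos\frac\varphi N,\ (N+\cos\varphi)\sin\frac\varphi N,\ \sin\varphi\Big),\qquad\varphi\in\R/2\pi N\mathbb Z.
\]
In the cylindrical frame, up to $O(1/N)$, its first three derivatives are
\[
(-\sin\varphi,1,\cos\varphi),\qquad(-\cos\varphi,0,-\sin\varphi),\qquad(\sin\varphi,0,-\cos\varphi).
\]
Their determinant is $-1+O(1/N)$. We can therefore choose an analytic parameter $s\in\R/\mathbb Z$, vanishing at $\varphi=0$, for which $\det(\Br',\Br'',\Br''')$ is a nonzero constant. Then
\[
\Br''''=-k_1\Br'-k_2\Br''
\]
for some analytic functions $k_1,k_2$. The half-turn about the first axis maps $\Br(s)$ to $\Br(-s)$, so $k_1$ is odd and $k_2$ is even. Hence $\sigma=k_1-k_2'$ has mean zero.

We claim that $\sigma\not\equiv0$. Otherwise $v=\Br'''+k_2\Br'$ would be a constant vector with $\det(\Br',\Br'',v)\ne0$ everywhere. By the $N$-fold rotational symmetry, $v$ would be vertical. But the vertical component of $\Br_\varphi\times\Br_{\varphi\varphi}$ equals $\cos\varphi+O(1/N)$, which changes sign.

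For a periodic function $\lambda$, put $\Bg=\Br''+\lambda\Br'$. In the basis $\Br',\Br'',\Br'''$ we have
\[
\Bg=(\lambda,1,0),\qquad\Bg'=(\lambda',\lambda,1),\qquad\Bg''=(\lambda''-k_1,\,2\lambda'-k_2,\,\lambda).
\]
So $\det(\Bg',\Br',\Bg)\ne0$. For small $z_0$ the annulus is embedded and negatively curved, and \eqref{4.5} becomes
\[
z'=-\lambda z-\tfrac12(k_1-k_2\lambda-\lambda''+3\lambda\lambda'-\lambda^3)z^2.
\]
If $\lambda=\eps$ is a nonzero constant, then $P'(0)=e^{-\eps}\ne1$. If $\lambda=-\rho'/\rho$ with $\rho>0$ periodic, the equation reads $(\rho/z)'=\frac12(\rho'''+k_2\rho'+k_1\rho)$. In that case
\[
\frac{\rho(0)}{P(z)}=\frac{\rho(0)}z+\frac12\int_0^1\sigma\rho\,ds.
\]
The choice $\rho=1$ gives $P=\mathrm{id}$. The choice $\rho=1+\eps\sigma$ gives $P'(0)=1$ and $P\ne\mathrm{id}$. As $\eps\to0$ the width $z_0$ can be kept fixed, and the three real-analytic annuli approach one another in $C^\infty$. This completes the proof of Theorem~\ref{th4}.

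\end{document}
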